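\documentclass[10pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\leg}[2]{\left(\frac{#1}{#2}\right)}

\title[Large remainders in mean value formulas for class numbers]{On large values of the remainders in Gauss's mean value formulas for class numbers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We give lower bounds for the remainders in Gauss's formulas for the mean value of the class number of definite and of indefinite binary quadratic forms. Each remainder exceeds
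\[
\sqrt{x}\,\exp\bigl((2+o(1))\sqrt{\log x}/\log\log x\bigr)
\]
in absolute value somewhere in every large dyadic interval, so none of them is $O(\sqrt{x}(\log x)^A)$. The previous bound, for definite forms, was $\sqrt{x\log x}$. We expect the constant $2$ to be optimal. We also bound from below the frequency of large values, and we obtain values of either sign with $\sqrt2$ in place of $2$. The proofs are unconditional. They average the remainder along progressions whose modulus is a product of small primes, and exploit the positivity of $L(0,\psi)$ for odd real characters $\psi$.
\end{abstract}

\maketitle

\section{Introduction}

Let $h(d)$ denote the number of proper equivalence classes of primitive integral binary quadratic forms of non-square discriminant $d$, taken positive definite when $d<0$. For $d>0$ put $\varepsilon_d=(t+u\sqrt d)/2$, where $(t,u)$ is the least positive solution of $t^2-du^2=4$. For all other integers $d$ we read $h(d)$ and $h(d)\log\varepsilon_d$ as zero. The \emph{remainders in Gauss's mean value formulas} are
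\begin{equation}\label{eq:remainders}
\begin{aligned}
E_1^-(x)&=\sum_{n\le x}h(-n)-\frac{\pi}{18\zeta(3)}x^{3/2}+\frac{3}{2\pi^2}x,\\
E_4^-(x)&=\sum_{n\le x}h(-4n)-\frac{4\pi}{21\zeta(3)}x^{3/2}+\frac{2}{\pi^2}x,\\
E_1^+(x)&=\sum_{n\le x}h(n)\log\varepsilon_n-\frac{\pi^2}{18\zeta(3)}x^{3/2}+\frac{3}{\pi^2}(C+\log x)x,\\
E_4^+(x)&=\sum_{n\le x}h(4n)\log\varepsilon_{4n}-\frac{4\pi^2}{21\zeta(3)}x^{3/2}+\frac{4}{\pi^2}\Bigl(C+\frac83\log2+\log x\Bigr)x,
\end{aligned}
\end{equation}
where $C=\log(2\pi)-\zeta'(2)/\zeta(2)-1$. All four are expected to be $O(x^{1/2+\varepsilon})$. We ask what has to stand in place of $x^{\varepsilon}$, and in particular whether a power of $\log x$ can suffice.

\subsection{Historical remarks}
The sums defining $E_4^-$ and $E_4^+$ come from Articles 302 and 304 of the \emph{Disquisitiones} \cite{Gauss}. Their leading terms were confirmed by Lipschitz and Mertens in the definite case, and by Siegel \cite{Siegel} in the indefinite case. Vinogradov obtained power savings for definite forms, and Shintani \cite{Shintani} reached $O(x^{3/4+\varepsilon})$ for both signs of the discriminant. The exponent was lowered to $21/32$ by Chamizo and Iwaniec \cite{CI} and by Chamizo and Ubis \cite{CU}. Recently Jia, Luo, Song and Xiong \cite{JLSX} reached $55/84$, using estimates of Bellotti and Kerr \cite{BK}.

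Much less is known from below. The best published result of which we are aware is due to K\"uhleitner \cite{Kuhleitner}, who showed that the remainder for definite forms is $\Omega_\pm(\sqrt{x\log x})$. It is the counterpart of the theorems of Szeg\H{o} \cite{Szego} and Tsang \cite{Tsang} on lattice points in a ball; see the survey \cite{IKKN}. Bounds of this kind are read off from a series of Vorono\"{\i} type, whose frequencies are the numbers $\sqrt n$.

We work instead with rational frequencies. As in Soundararajan's resonance method \cite{Sound}, we compute the mean of the remainder against a non-negative weight which puts many of its terms in phase. Our weight is supported on one arithmetic progression, with a highly composite modulus. Such averages were applied to the mean of Euler's function by Erd\H{o}s and Shapiro \cite{ES} and by Montgomery \cite{Montgomery}. P\'etermann \cite{Petermann} applied them to sums of powers of divisors, and found lower bounds of the same shape as ours. They also underlie Maier's matrix method \cite{Maier}. For divisor sums the individual terms can already be very large. Here each term is only $O(\sqrt{x}\log x)$, and a large value has to build up over many consecutive discriminants.

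\subsection{Main results}
Put $\LL(X)=\sqrt{\log X}/\log\log X$.

\begin{theorem}[Main Theorem]\label{thm:main}
Let $E$ be any of the four functions in \eqref{eq:remainders}. As $X\to+\infty$ we have
\begin{equation}\label{eq:main_abs}
\sup_{X\le x\le 2X}\frac{|E(x)|}{\sqrt x}\ \ge\ \exp\bigl((2+o(1))\LL(X)\bigr),
\end{equation}
and, for each choice of sign,
\begin{equation}\label{eq:main_sign}
\sup_{X\le x\le 2X}\frac{\pm E(x)}{\sqrt x}\ \ge\ \exp\bigl((\sqrt2+o(1))\LL(X)\bigr).
\end{equation}
In particular, for no $A$ is $E(x)$ bounded from above, or from below, by a constant multiple of $\sqrt x(\log x)^A$.
\end{theorem}

By the class number formula, $E$ is the remainder in a weighted sum of the values $L(1,\chi_d)$. The proof has three parts.
\begin{itemize}
\item In Section \ref{sec:model} we replace $L(1,\chi_d)$ by its mean over a residue class modulo $Q$, where $Q$ is essentially a product of the first primes. The resulting remainder is periodic. Its value at the origin is a combination of values $L(0,\psi)$ in which nothing cancels.
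\item In Section \ref{sec:short} we compare the true remainder with the periodic one on short intervals starting at multiples of $Q$. The large sieve lets us take $Q$ almost as large as $X$, and this gives \eqref{eq:main_abs}.
\item In Section \ref{sec:long} we make the comparison over a whole period, which is what is needed to identify the sign. Poisson summation lets us take $Q$ almost as large as $\sqrt X$, and this gives \eqref{eq:main_sign}.
\end{itemize}

The second part also shows how often large values occur. We obtain \eqref{eq:main_abs} as the extreme case of the following statement.

\begin{theorem}[Main Theorem, with frequencies]\label{thm:tail}
Let $E$ be any of the four functions in \eqref{eq:remainders}, and fix $0<\eta<1$. As $X\to+\infty$, uniformly for
\[
(\log X)^2\le V\le\exp\bigl((2-\eta)\LL(X)\bigr),
\]
the set of $x\in[X,2X]$ with $|E(x)|\ge V\sqrt x$ has Lebesgue measure at least
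\begin{equation}\label{eq:tail}
X\exp\bigl(-(1+o(1))(\log V\,\log\log V)^2\bigr).
\end{equation}
\end{theorem}

\begin{remark}
We expect equality in \eqref{eq:main_abs}. The quantity \eqref{eq:tail} falls below $1$ when $\log V$ passes $(2+o(1))\LL(X)$, and Theorem \ref{thm:model} shows that our lower bound for the periodic remainder is sharp. We do not prove a matching upper bound for $E$, which would contain the conjecture $E(x)\ll x^{1/2+\varepsilon}$. Nor do we obtain the constant $2$ for a prescribed sign.
\end{remark}

\section{Notation}\label{sec:notation}

This section fixes our conventions and records the standard results that we use.

\subsection{Numbers and asymptotics}
The letter $p$ denotes a prime, $\tau$ the divisor function, $\varphi$ Euler's function and $\mu$ the M\"obius function. We write $e(u)=e^{2\pi iu}$, and $\|u\|$ for the distance from $u$ to $\Z$. The notation $q\mid k^\infty$ means that every prime factor of $q$ divides $k$. Implied constants, and the rates in $o(1)$ terms, may depend on the fixed parameters $\eta$, $\delta$ and $w$ introduced below.

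\subsection{Dirichlet characters}
We use the following three facts.
\begin{itemize}
\item \emph{The P\'olya--Vinogradov inequality} \cite[Theorem 12.5]{IK}. The sum of a non-principal character modulo $k$, primitive or not, over any interval is $O(\sqrt k\log k)$.
\item \emph{The large sieve} \cite[Theorem 7.13]{IK}. If $\chi$ runs over the primitive characters of conductor at most $K$, then
\[
\sum_\chi\Bigl|\sum_{n\le N}b_n\chi(n)\Bigr|^2\le(N+K^2)\sum_{n\le N}|b_n|^2.
\]
\item \emph{The Landau--Page theorem} \cite[Theorem 11.4 and Corollary 11.10]{MV}. With at most one exception, the non-principal real primitive characters of conductor at most $K$ satisfy $L(1,\chi)\gg1/\log K$.
\end{itemize}

\subsection{Class numbers}
We fix a sign $\nu\in\{1,-1\}$ and a set $\D$, equal to one of
\[
\D_1=\{d\in\Z: d\equiv0,1\bmod4\},\qquad \D_4=4\Z .
\]
For non-zero $d\in\D$, the Kronecker symbol $\chi_d=\leg{d}{\cdot}$ is a character modulo $|d|$, and it is principal exactly when $d$ is a square. Put $a(d)=L(1,\chi_d)$ if $d\in\D$ is not a square, and $a(d)=0$ otherwise. Then $0\le a(d)\ll\log(2+|d|)$.

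Dirichlet's formula states that $h(d)\log\varepsilon_d=\sqrt d\,L(1,\chi_d)$ for non-square discriminants $d>0$, and that $h(d)=\sqrt{|d|}\,L(1,\chi_d)/\pi$ for discriminants $d<-4$. Let $\lambda=\pi^2/(12\zeta(3))$ if $\D=\D_1$ and $\lambda=\pi^2/(28\zeta(3))$ if $\D=\D_4$, and set
\[
R(x)=\sum_{n\le x}\sqrt n\,a(\nu n)-\tfrac23\lambda x^{3/2}-(\alpha\log x+\beta)x .
\]
For suitable constants $\alpha$ and $\beta$, depending on $\nu$ and $\D=\D_j$, we have
\[
E_j^+(x)=R(jx)\quad(\nu=1),\qquad E_j^-(x)=\pi^{-1}R(jx)+O(1)\quad(\nu=-1).
\]
Constant factors in $X$ or $V$ do not affect Theorems \ref{thm:main} and \ref{thm:tail}, so it suffices to prove them for $R$. The upper bounds quoted in the introduction give
\begin{equation}\label{eq:R_upper}
R(x)\ll x^{4/5}.
\end{equation}
Let $X\le x\le2X$ and $0\le\xi\le\sqrt X$. Since $\sqrt u=\sqrt x+O(1)$ for $x\le u\le x+\xi$, we have
\begin{equation}\label{eq:increment}
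\frac{R(x+\xi)-R(x)}{\sqrt x}=\sum_{x<n\le x+\xi}a(\nu n)-\lambda\xi+O\Bigl(\frac{(1+\xi)\log X}{\sqrt X}\Bigr).
\end{equation}

\subsection{Periodic functions}
Let $B(u)=u-\lfloor u\rfloor-\frac12$ for $u\notin\Z$, and $B(u)=0$ for $u\in\Z$. This function is odd, and
\begin{equation}\label{eq:distribution}
\sum_{j\bmod m}B(u+j/m)=B(mu).
\end{equation}
If $f\colon\Z\to\R$ has period $k$ and mean $\bar f$, we define its \emph{periodic remainder} by
\[
\Psi_f(\xi)=-\sum_{r\bmod k}f(r)B\Bigl(\frac{\xi-r}{k}\Bigr)\qquad(\xi\in\R).
\]
By \eqref{eq:distribution} this does not depend on which period $k$ is used. The function $\Psi_f$ is linear in $f$, has period $k$ and has mean zero. For $\xi\le\xi'$ it satisfies
\begin{equation}\label{eq:Psi_increment}
\Psi_f(\xi')-\Psi_f(\xi)=\sum_{\xi<n\le\xi'}f(n)-\bar f\,(\xi'-\xi)+O(\max|f|).
\end{equation}
Replacing $f(n)$ by $f(-n)$ replaces $\Psi_f(\xi)$ by $-\Psi_f(-\xi)$.

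\subsection{The modulus}
For a large parameter $y$ we put
\[
Q=8\prod_{5\le p\le y}p,\qquad W=\exp\Bigl(\frac{2\sqrt y}{\log y}\Bigr),\qquad H=\exp(12\sqrt y).
\]
The prime $3$ is left out of $Q$ in order to produce values of both signs. By the prime number theorem, as $y\to+\infty$,
\begin{equation}\label{eq:PNT}
\log Q\sim y,\qquad \sum_{p\le y}p^{-1/2}\sim\log W .
\end{equation}
In particular, if $Q\le X$ then $W$, $H$ and $\tau(Q)$ are all $X^{o(1)}$.

\section{The periodic model}\label{sec:model}

In this section we compute the mean of $a(d)$ that is predicted for a residue class modulo $Q$, and we determine the size of the associated periodic remainder.

For $q=2^jq'$ with $q'$ odd, and $d\in\Z$, put
\[
g_q(d)=\one_\D(d)\leg d2^{j}\leg d{q'},\qquad b(d)=\one_\D(d)\Bigl(1-\frac12\leg d2\Bigr)^{-1}.
\]
Here $\leg d2$ equals $0$, $1$ or $-1$ according as $4\mid d$, $d\equiv1\bmod8$ or $d\equiv5\bmod8$. The function $g_q$ has period $8q$, and $a(d)=\sum_{q\ge1}g_q(d)/q$ whenever $d$ is not a square. Let $g_q^*(d)$ be the mean of $g_q$ over the class of $d$ modulo $Q$, and define
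\[
a_Q(d)=\kappa\,b(d)\prod_{5\le p\le y}\Bigl(1-\frac1p\leg dp\Bigr)^{-1},\qquad
\kappa=\prod_{p\nmid Q}\Bigl(1+\frac1{p(p+1)}\Bigr)\in[1,2].
\]

\begin{lemma}\label{lem:mean}
The function $a_Q$ has period $Q$ and mean $\lambda$, and $0\le a_Q\ll\log y$. For all $d\in\Z$ and $Z\ge1$,
\[
\sum_{q\le Z}\frac{g_q^*(d)}q=a_Q(d)+O\bigl(Z^{-1/2}W^2\bigr).
\]
\end{lemma}

\begin{proof}
Write $q=q_1q_2$ with $q_1\mid Q^\infty$ and $(q_2,Q)=1$. The function $g_{q_1}$ has period $Q$. By the Chinese remainder theorem, $g_q^*(d)=g_{q_1}(d)\varphi(q_2)/q_2$ if $q_2$ is a square, and $g_q^*(d)=0$ otherwise. Multiplying out the Euler product gives $\sum_{q\ge1}g_q^*(d)/q=a_Q(d)$. By \eqref{eq:PNT}, the terms with $q>Z$ contribute at most
\[
\sum_{q_1\mid Q^\infty}\frac1{q_1}\sum_{m^2>Z/q_1}\frac1{m^2}\le\frac2{\sqrt Z}\prod_{p\le y}(1-p^{-1/2})^{-1}\ll\frac{W^2}{\sqrt Z}.
\]
The bound for $a_Q$ is Mertens' theorem. The factor of $a_Q$ at a prime $5\le p\le y$ has mean $1+1/(p(p+1))$, and the product of these numbers over all odd primes is $\pi^2/(7\zeta(3))$. The mean of $b$ is $7/12$ for $\D_1$ and $1/4$ for $\D_4$. Hence $a_Q$ has mean $\lambda$.
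\end{proof}

From now on $\Psi$ denotes the periodic remainder of $n\mapsto a_Q(\nu n)$. The next theorem is the source of all our large values.

\begin{theorem}\label{thm:model}
As $y\to+\infty$, the following estimates hold.
\begin{enumerate}
\item[(i)] Both $-\nu\Psi(0)$ and $\nu\bigl(\Psi(Q/3)+\Psi(2Q/3)\bigr)$ are at least $W^{1+o(1)}$.
\item[(ii)] We have $\sup_\xi|\Psi(\xi)|\le W^{1+o(1)}$.
\item[(iii)] The mean of $\Psi$ over any interval of length $H$ is $o(1)$.
\end{enumerate}
\end{theorem}

\begin{proof}
Changing $\nu$ replaces $\Psi(\xi)$ by $-\Psi(-\xi)$, so we may assume that $\nu=1$.

\smallskip
\textbf{Step 1: a decomposition with non-negative coefficients.}
For odd $q$ let $\psi_q=\leg{\cdot}{q}$ be the Jacobi symbol, and put $f_q=b\psi_q$. Then
\begin{equation}\label{eq:decomposition}
a_Q=\kappa\sum_{q\mid(Q/8)^\infty}\frac{f_q}q,\qquad \Psi=\kappa\sum_{q\mid(Q/8)^\infty}\frac{\Psi_{f_q}}q .
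\end{equation}
These series converge absolutely, and all their terms have period $Q$. If $\D=\D_4$ then $b=\one_{4\Z}$. If $\D=\D_1$, and $\chi_4$ denotes the principal character modulo $4$, then
\[
b=\one_{4\Z}+\tfrac23(\chi_4+\chi_{-4})+\tfrac13(\chi_8+\chi_{-8}).
\]
Indeed, both sides take the values $1,2,0,0,1,\frac23,0,0$ on the classes $0,1,\dots,7$ modulo $8$.

Call a function \emph{elementary} if it has the form $\one_{4\Z}\psi_q$ or $\chi\psi_q$, where $q\mid(Q/8)^\infty$ and $\chi$ is a character modulo $8$. We have written $a_Q$ as a combination of elementary functions with non-negative coefficients. The coefficient of $\one_{4\Z}\psi_q$ is $\kappa/q$.

\smallskip
\textbf{Step 2: positivity.}
Let $\psi$ be a real character modulo $k$, so that $\Psi_\psi(0)=\sum_{r\bmod k}\psi(r)B(r/k)$. This sum vanishes if $\psi$ is even. If $\psi$ is odd and is induced by the primitive character $\psi^*$ of conductor $k^*$, then
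\begin{equation}\label{eq:L0}
-\Psi_\psi(0)=L(0,\psi)=\frac{\sqrt{k^*}}\pi L(1,\psi^*)\prod_{p\mid k}\bigl(1-\psi^*(p)\bigr)\ge0 .
\end{equation}
For $f=\one_{4\Z}\psi_q$ we have $f(4n)=\psi_q(n)$, and hence $\Psi_f(\xi)=\Psi_{\psi_q}(\xi/4)$. Therefore $\Psi_f(0)\le0$ for every elementary $f$.

Since $3\nmid Q$, every elementary $f$ satisfies $f(3n)=s_ff(n)$ for all $n$, with a sign $s_f=\pm1$. By \eqref{eq:distribution},
\[
\sum_{j=0}^2\Psi_f(jQ/3)=\sum_{r\bmod Q}f(r)B(3r/Q)=s_f\Psi_f(0).
\]
It follows that
\begin{equation}\label{eq:thirds}
\Psi_f(Q/3)+\Psi_f(2Q/3)=(s_f-1)\Psi_f(0)\ge0 .
\end{equation}

\smallskip
\textbf{Step 3: the lower bounds.}
By Step 2 we may discard any elementary terms when bounding the two quantities in (i) from below. We keep only the functions $\one_{4\Z}\psi_q$ with $q$ in the set
\[
\mathcal S=\{q\mid Q/8:\ \psi_q(-1)=\psi_q(3)=-1\}.
\]
These $q$ are squarefree, so the characters $\psi_q$ are primitive. By \eqref{eq:L0}, \eqref{eq:thirds} and the Landau--Page theorem, both quantities are at least
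\[
\sum_{q\in\mathcal S}\frac{L(1,\psi_q)}{\pi\sqrt q}\gg\frac1{\log Q}\Bigl(\sum_{q\in\mathcal S}q^{-1/2}-1\Bigr).
\]
The pair $(\psi_q(-1),\psi_q(3))$ equals $(1,-1)$ for $q=5$ and $(-1,-1)$ for $q=7$. So for each squarefree $q$ with all prime factors in $[11,y]$, one of $q$, $5q$, $7q$ and $35q$ belongs to $\mathcal S$. Hence
\[
\sum_{q\in\mathcal S}q^{-1/2}\ge35^{-1/2}\prod_{11\le p\le y}(1+p^{-1/2})=W^{1+o(1)}
\]
by \eqref{eq:PNT}. As $\log Q=W^{o(1)}$, this proves (i).

\smallskip
\textbf{Step 4: the upper bounds.}
The sum of a character modulo $k$ over an interval differs from its mean times the length of the interval by $O(\sqrt k\log 2k)$. This is the P\'olya--Vinogradov inequality if the character is non-principal. For the principal character the difference is $O(\tau(k))$. By Step 1 and \eqref{eq:Psi_increment}, all increments of $\Psi_{f_q}$ are therefore $O(\sqrt q\log2q)$. Since $\Psi_{f_q}$ has mean zero,
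\[
\sup_\xi|\Psi_{f_q}(\xi)|\ll\sqrt q\log2q .
\]
Using $\log 2q\ll y\,q^{1/y}$ in \eqref{eq:decomposition}, we get
\[
\sup_\xi|\Psi(\xi)|\ll y\prod_{5\le p\le y}\bigl(1-p^{-1/2+1/y}\bigr)^{-1}=W^{1+o(1)},
\]
which is (ii).

Now put $\rho=1/(2\log y)$. The function $\Psi_{f_q}$ has period $8q$ and mean zero. Its mean over an interval of length $H$ is thus
\[
\ll\sqrt q\,(\log2q)\min(1,q/H)\ll\rho^{-1}H^{-\rho}q^{1/2+2\rho}.
\]
We have $H^{-\rho}=W^{-3}$, and $p^{2\rho}\le e$ for $p\le y$. So the mean of $\Psi$ over such an interval is
\[
\ll\rho^{-1}W^{-3}\prod_{5\le p\le y}\bigl(1-p^{-1/2+2\rho}\bigr)^{-1}\le W^{e-3+o(1)}=o(1),
\]
which is (iii).
\end{proof}

\section{Short intervals}\label{sec:short}

Here we prove Theorem \ref{thm:tail}, and with it \eqref{eq:main_abs}. The main technical point is that $a_Q$ gives the true mean of $a$ in a progression even when the progression has only $X^\eta$ terms.

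\begin{proposition}\label{prop:short}
Fix $0<\eta\le\frac12$, and suppose that $Q\le X^{1-\eta}$. Let $\mathcal M$ be the set of integers $m$ with $X\le Qm\le\frac32X$, and let $M=\#\mathcal M$. Then, uniformly for integers $1\le r\le H$,
\[
\frac1M\sum_{m\in\mathcal M}a\bigl(\nu(Qm+r)\bigr)=a_Q(\nu r)+O\bigl(X^{-\eta^2/60}\bigr).
\]
\end{proposition}

We first deduce the theorem from this proposition.

\begin{proof}[Proof of Theorem \ref{thm:tail}]
Fix $0<\delta\le\eta/4$ and take
\[
y=(1+\delta)^2(\log V\,\log\log V)^2 .
\]
Then $y\to+\infty$ with $X$, and $W=V^{1+\delta+o(1)}$. The upper bound on $V$ gives $\log V\log\log V\le(1-\eta/2)\sqrt{\log X}$. Hence $y\le(1-\eta/4)^2\log X$, and $Q\le X^{1-\eta/4}$ for large $X$. So Proposition \ref{prop:short} applies with $\eta/4$ in place of $\eta$.

By parts (i) and (iii) of Theorem \ref{thm:model}, there is $\xi\in[0,H]$ with $|\Psi(\xi)-\Psi(0)|\ge W^{1+o(1)}$. For $m\in\mathcal M$ put
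\[
D_m=\frac{R(Qm+\xi)-R(Qm)}{\sqrt{Qm}} .
\]
We apply \eqref{eq:increment}, then Proposition \ref{prop:short} for each $1\le r\le\xi$, and then \eqref{eq:Psi_increment}. Since $H=X^{o(1)}$, this gives
\[
\frac1M\sum_{m\in\mathcal M}D_m=\sum_{0<r\le\xi}a_Q(\nu r)-\lambda\xi+o(1)=\Psi(\xi)-\Psi(0)+O(\log y).
\]
Thus the mean of $|D_m|$ is at least $V^{1+\delta/2}$ for large $X$. On the other hand $D_m\ll H\log X$ by \eqref{eq:increment}. So there are at least $M/(H\log X)$ values of $m$ with $|D_m|\ge\frac12V^{1+\delta/2}$.

For each such $m$, one of the points $Qm$ and $Qm+\xi$, say $x_m$, satisfies
\[
|R(x_m)|\ge\tfrac14V^{1+\delta/2}\sqrt X .
\]
By \eqref{eq:increment}, $R$ varies by $O(\sqrt X\log X)$ on $[x_m,x_m+1]$. As $\log X\le\sqrt V$, we have $|R(x)|\ge V\sqrt x$ throughout this interval. These intervals lie in $[X,2X]$, and they are disjoint because $H+1<Q$. Since $M\asymp X/Q$ and $\log\log X=o(y)$, their total length is at least
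\[
\frac M{H\log X}=X\exp\bigl(-(1+o(1))y\bigr).
\]
The theorem follows because $\delta$ can be taken arbitrarily small.
\end{proof}

\begin{proof}[Proof of \eqref{eq:main_abs}]
Take $V=\exp((2-\eta)\LL(X))$ in Theorem \ref{thm:tail}. The set considered there has positive measure for large $X$, and $\eta>0$ is arbitrary.
\end{proof}

It remains to prove Proposition \ref{prop:short}. We need to know that very few quadratic characters have large partial sums. We apply the large sieve to a high power of the sum, a standard device in the study of $L(1,\chi_d)$; compare \cite{Elliott,GS}.

\begin{lemma}\label{lem:sieve}
Fix $0<\eta\le\frac12$ and put $\delta=\eta/20$. All but at most $X^{\eta/2+o(1)}$ fundamental discriminants $d_0$ with $|d_0|\le2X$ satisfy
\begin{equation}\label{eq:good}
\Bigl|\sum_{n\le u}\chi_{d_0}(n)\Bigr|\le u^{1-\delta}\qquad\text{for all }u\ge X^{\eta/4}.
\end{equation}
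\end{lemma}

\begin{proof}
Write $S(u)$ for the sum in \eqref{eq:good}. Since $|S(u)|\le2X$, the inequality can only fail for $u\le X^2$. Consider the points
\[
u_j=X^{\eta/4}\bigl(1+\tfrac14X^{-2\delta}\bigr)^j\le X^2\qquad(j\ge0),
\]
of which there are $O(X^{2\delta}\log X)$. If \eqref{eq:good} fails at $u$, and $u_j$ is the last of these points with $u_j\le u$, then
\[
|S(u)-S(u_j)|\le\tfrac14u_jX^{-2\delta}+1\le\tfrac12u_j^{1-\delta},
\]
so that $|S(u_j)|\ge\frac12u_j^{1-\delta}$.

Fix $j$, and let $k$ be the least integer with $u_j^k\ge X^2$. Then $k\le8/\eta+1$ and $u_j^k\le X^4$. We can write $S(u_j)^k=\sum_{n\le u_j^k}b_n\chi_{d_0}(n)$, where the coefficients $b_n\le X^{o(1)}$ do not depend on $d_0$. The large sieve gives
\[
\sum_{|d_0|\le2X}|S(u_j)|^{2k}\le u_j^{2k}X^{o(1)} .
\]
Hence $|S(u_j)|\ge\frac12u_j^{1-\delta}$ holds for at most $4^ku_j^{2k\delta}X^{o(1)}\le X^{8\delta+o(1)}$ discriminants. Summing over $j$ gives the bound $X^{10\delta+o(1)}$.
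\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:short}]
Put $d_m=\nu(Qm+r)$, so that $|d_m|\le2X$ for large $X$. If $\nu r\notin\D$ then both sides vanish, so assume that $\nu r\in\D$. Write $d_m=d_0\ell^2$, where $\ell\ge1$ and $d_0$ is a fundamental discriminant or $d_0=1$. Call $m$ \emph{bad} if $d_0=1$ or if $d_0$ violates \eqref{eq:good}. Put $Z=X^{\eta/2}$ and $\delta=\eta/20$.

\smallskip
\textbf{Step 1: there are few bad $m$.}
Let $Q_1$ be the product of the primes $5\le p\le y$ that do not divide $r$. Then $Q_1\ge Q/(8H)$. For fixed $d_0$, the congruence $d_0\ell^2\equiv\nu r\bmod Q_1$ has at most $\tau(Q)$ solutions $\ell$ modulo $Q_1$, and $\ell\le\sqrt{2X}$. So each $d_0$ arises from at most $X^{o(1)}(1+\sqrt X/Q)$ values of $m$. We have $M\asymp X/Q\ge X^\eta$. By Lemma \ref{lem:sieve}, the proportion of bad $m$ is therefore at most
\[
X^{\eta/2+o(1)}\bigl(X^{-\eta}+X^{-1/2}\bigr)\le X^{-\eta/2+o(1)} .
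\]

\smallskip
\textbf{Step 2: truncation.}
If $m$ is not bad, then for all $u\ge1$
\[
\Bigl|\sum_{n\le u}\chi_{d_m}(n)\Bigr|
=\Bigl|\sum_{k\mid\ell}\mu(k)\chi_{d_0}(k)\sum_{n\le u/k}\chi_{d_0}(n)\Bigr|
\le\tau(\ell)\bigl(u^{1-\delta}+X^{\eta/4}\bigr).
\]
Partial summation gives
\[
a(d_m)-\sum_{q\le Z}\frac{g_q(d_m)}q\ll\tau(\ell)\bigl(Z^{-\delta}+X^{\eta/4}Z^{-1}\bigr)\le X^{-\eta^2/40+o(1)} .
\]
If $m$ is bad, this difference is $O(\log X)$. By Step 1, its mean over $\mathcal M$ is $O(X^{-\eta^2/60})$.

\smallskip
\textbf{Final step.}
Since $8\mid Q$, the function $m\mapsto g_q(d_m)$ has period $q$, and its mean is $g_q^*(\nu r)$. By Lemma \ref{lem:mean},
\[
\frac1M\sum_{m\in\mathcal M}\sum_{q\le Z}\frac{g_q(d_m)}q=\sum_{q\le Z}\frac{g_q^*(\nu r)}q+O\Bigl(\frac ZM\Bigr)=a_Q(\nu r)+O\bigl(X^{-\eta/4+o(1)}\bigr).
\]
Together with Step 2, this proves the proposition.
\end{proof}

\section{Long intervals}\label{sec:long}

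A large increment of $R$ does not tell us which endpoint is responsible for it. To prove \eqref{eq:main_sign} we follow $R$ through a whole period and compare it with its global mean. Fix a smooth function $w\ge0$, supported in $[\frac54,\frac74]$, with $\int w=1$. In this section $M=X/Q$.

\begin{proposition}\label{prop:long}
Fix $0<\eta<\frac14$, and suppose that $Q\le X^{1/2-\eta}$. Then, uniformly for $0\le\xi\le Q$,
\[
\frac1M\sum_{m\in\Z}w\Bigl(\frac mM\Bigr)\sum_{0<r\le\xi}a\bigl(\nu(Qm+r)\bigr)=\sum_{0<r\le\xi}a_Q(\nu r)+O(1).
\]
\end{proposition}

\begin{lemma}\label{lem:global}
For $X\ge2$ we have
\[
\frac1X\int_0^\infty w\Bigl(\frac uX\Bigr)\frac{R(u)}{\sqrt u}\,du\ll(\log X)^2 .
\]
\end{lemma}

These two statements complete the proof of Theorem \ref{thm:main}, as follows.

\begin{proof}[Proof of \eqref{eq:main_sign}]
Fix $0<\eta<\frac14$ and take $y=(\frac12-2\eta)\log X$. Then $Q\le X^{1/2-\eta}$ for large $X$, and
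\[
W=\exp\bigl((\sqrt{2-8\eta}+o(1))\LL(X)\bigr).
\]
For $0\le\xi\le Q$ put
\[
G(\xi)=\frac1M\sum_{m\in\Z}w\Bigl(\frac mM\Bigr)\frac{R(Qm+\xi)}{\sqrt{Qm}} .
\]
The weights $w(m/M)/M$ are non-negative, and by Poisson summation their sum is $1+O(X^{-10})$. By \eqref{eq:increment}, Proposition \ref{prop:long} and \eqref{eq:Psi_increment},
\[
G(\xi)-G(0)=\Psi(\xi)-\Psi(0)+O(\log y).
\]
The mean of $\Psi$ over $[0,Q]$ is zero. Hence $G(\xi)=\Psi(\xi)+\bar G+O(\log y)$, where $\bar G$ is the mean of $G$ over $[0,Q]$. The function $w(u/X)u^{-1/2}$ has derivative $O(X^{-3/2})$. So \eqref{eq:R_upper} and Lemma \ref{lem:global} give
\[
\bar G=\frac1X\int_0^\infty w\Bigl(\frac uX\Bigr)\frac{R(u)}{\sqrt u}\,du+O\bigl(QX^{-3/2}X^{4/5}\bigr)\ll(\log X)^2 .
\]
We conclude that
\[
G(\xi)=\Psi(\xi)+O\bigl((\log X)^2\bigr)\qquad(0\le\xi\le Q).
\]
By Theorem \ref{thm:model}(i), one of the numbers $G(0)$, $G(Q/3)$, $G(2Q/3)$ is at least $W^{1+o(1)}$, and another is at most $-W^{1+o(1)}$. All the points $Qm+\xi$ that occur in $G$ lie in $[X,2X]$. So $R(x)/\sqrt x$ takes values of both signs and of size at least $W^{1+o(1)}$ in this interval. Since $\eta$ can be taken arbitrarily small, \eqref{eq:main_sign} follows.
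\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:long}]
Put $Z=X^{1-\eta/2}$, and note that $M\ge X^{1/2+\eta}$.

\smallskip
\textbf{Step 1: truncation.}
If $d\in\D$ is not a square and $|d|\le2X$, the P\'olya--Vinogradov inequality and partial summation give
\[
a(d)=\sum_{q\le Z}\frac{g_q(d)}q+O\Bigl(\frac{\sqrt X\log X}Z\Bigr).
\]
The total contribution of these error terms is $O(Q\sqrt X(\log X)/Z)=o(1)$. The integers $Qm+r$ with $0<r\le Q$ are distinct, so $O(\sqrt X)$ of those that occur are squares. Replacing $a$ by the truncated sum at these points costs $O(\sqrt X(\log X)/M)=o(1)$. Up to $o(1)$, the left side in the proposition is therefore
\begin{equation}\label{eq:truncated}
\sum_{q\le Z}\frac1q\sum_{0<r\le\xi}\frac1M\sum_{m\in\Z}w\Bigl(\frac mM\Bigr)g_q\bigl(\nu(Qm+r)\bigr).
\end{equation}

\smallskip
\textbf{Step 2: Fourier expansion.}
Let $k=8q$ and write
\[
g_q(\nu n)=\sum_{-k/2<t\le k/2}\gamma_q(t)\,e(tn/k).
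\]
If $u$ is a unit modulo $k$ with $u\equiv1\bmod8$, then $g_q(ud)=\pm g_q(d)$, with a sign independent of $d$. Hence $|\gamma_q|$ is constant on the orbit of $t$ under these units. They form a subgroup of index $4$, so the orbit has at least $\frac14\varphi(k/(t,k))$ elements. Parseval's identity gives $\sum_t|\gamma_q(t)|^2\le1$, and so
\begin{equation}\label{eq:gauss}
|\gamma_q(t)|\le X^{o(1)}\sqrt{(t,k)/k}.
\end{equation}
By Poisson summation, the sum $M^{-1}\sum_mw(m/M)e(m\theta)$ is $1+O(X^{-10})$ if $\theta\in\Z$, and it is $O(X^{-10})$ if $\|\theta\|>X^{\eta/4}/M$. It is always $O(1)$. We apply this with $\theta=tQ/k$. The terms $O(X^{-10})$ contribute $o(1)$ to \eqref{eq:truncated} in total.

\smallskip
\textbf{Step 3: the main term.}
The sum of $\gamma_q(t)e(tr/k)$ over those $t$ with $k\mid tQ$ is the mean of $g_q(\nu(Qm+r))$ over $m$, which is $g_q^*(\nu r)$. By Lemma \ref{lem:mean}, these $t$ contribute
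\[
\sum_{0<r\le\xi}a_Q(\nu r)+O\bigl(QZ^{-1/2}W^2\bigr)+o(1)=\sum_{0<r\le\xi}a_Q(\nu r)+o(1).
\]

\smallskip
\textbf{Step 4: the remaining frequencies.}
We are left with the pairs $(k,t)$ for which $tQ\equiv c\bmod k$ for an integer $c$ satisfying
\begin{equation}\label{eq:near}
0<|c|\le kX^{\eta/4}/M .
\end{equation}
For these pairs $t\ne0$, so $\bigl|\sum_{0<r\le\xi}e(tr/k)\bigr|\le k/|t|$. By \eqref{eq:gauss} their contribution is at most
\begin{equation}\label{eq:offdiag}
X^{o(1)}\sum_{(k,t)}\frac{\sqrt{(t,k)}}{|t|\sqrt k}.
\end{equation}
Put $c_0=8ZX^{\eta/4}/M=8QX^{-\eta/4}$. Then $|c|\le c_0<Q$ for large $X$, and so $0<|tQ-c|\le X^2$. Given $t$ and $c$, there are thus at most $X^{o(1)}$ possibilities for the divisor $k$ of $tQ-c$. The number $g=(t,k)$ divides both $t$ and $c$, and $k\ge|c|MX^{-\eta/4}$ by \eqref{eq:near}. Hence \eqref{eq:offdiag} is at most
\[
\frac{X^{\eta/8+o(1)}}{\sqrt M}\sum_{1\le t\le4Z}\frac1t\sum_{g\mid t}\sqrt g\sum_{\substack{1\le c\le c_0\\ g\mid c}}\frac1{\sqrt c}.
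\]
The innermost sum is at most $2\sqrt{c_0}/g$. The whole expression is therefore at most
\[
X^{\eta/8+o(1)}\sqrt{c_0/M}=X^{\eta/4+o(1)}\sqrt Z/M\le X^{-\eta+o(1)},
\]
which completes the proof.
\end{proof}

For Lemma \ref{lem:global} we need the analytic continuation of the Dirichlet series of class numbers. Let $D_j(s)=\sum_{n\ge1}\sqrt n\,a(\nu n)n^{-s}$ be the series formed with $\D=\D_j$, and write $s=\sigma+it$. The corresponding series for all forms of non-square discriminant, primitive or not, are
\begin{equation}\label{eq:F}
F_1(s)=\zeta(2s)D_1(s),\qquad F_4(s)=4^{-s}\zeta(2s)D_1(s)+(1-4^{-s})\zeta(2s)D_4(s).
\end{equation}

\begin{proposition}[Shintani]\label{prop:shintani}
The functions $F_1$ and $F_4$ continue meromorphically to $\sigma>\frac12$, with no poles other than $s=1$ and $s=\frac32$. There is a constant $A$ such that, for $\frac12<\sigma\le2$ and outside fixed neighbourhoods of these poles, they are $O\bigl((\sigma-\frac12)^{-1}(2+|t|)^A\bigr)$.
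\end{proposition}

\begin{proof}
This is contained in \cite[Theorem 2]{Shintani}; see also \cite[Theorem 2.2]{CU}. Shintani's zeta functions have poles only at $1$ and $\frac32$. They have finite order and satisfy a functional equation, so they grow polynomially in vertical strips. For $\nu=-1$ they are constant multiples of $F_1$ and $F_4$. For $\nu=1$ they contain in addition explicit terms accounting for the square discriminants. Up to constants and powers of $2^{-s}$, these are $\zeta'(2s-1)$, $\zeta(2s-1)\zeta'(2s)/\zeta(2s)$ and $\zeta(2s-1)/(4^s-1)$, and each has the stated properties.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:global}]
For $\D=\D_j$ and $\sigma>\frac32$ we have
\[
\mathcal R(s):=\int_1^\infty R(u)u^{-s-1}\,du=\frac{D_j(s)}s-\frac{2\lambda/3}{s-3/2}-\frac\alpha{(s-1)^2}-\frac\beta{s-1}.
\]
By \eqref{eq:R_upper}, the function $\mathcal R$ is holomorphic for $\sigma>\frac45$. We also have $1/\zeta(2s)\ll(\sigma-\frac12)^{-1}$ for $\frac12<\sigma\le2$. By \eqref{eq:F} and Proposition \ref{prop:shintani}, $\mathcal R$ is then holomorphic for $\sigma>\frac12$, and
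\[
\mathcal R(s)\ll(\sigma-\tfrac12)^{-2}(2+|t|)^A\qquad(\tfrac12<\sigma\le2).
\]
The Mellin transform $\widetilde w(s)=\int_0^\infty w(u)u^{s-1}du$ is entire and decays faster than any power of $|t|$ in vertical strips. Mellin inversion gives
\[
\int_0^\infty w\Bigl(\frac uX\Bigr)\frac{R(u)}{\sqrt u}\,du=\frac1{2\pi i}\int_{(2)}\mathcal R(s)\,\widetilde w\bigl(s+\tfrac12\bigr)X^{s+1/2}\,ds .
\]
Moving the contour to $\sigma=\frac12+1/\log X$ shows that this is $O(X(\log X)^2)$.
\end{proof}

\end{document}
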